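# On the weight part of Serre's conjecture for $\mathrm{GL}_n$ over $\mathbb Q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\bar r$ be an irreducible $n$-dimensional mod $p$ representation of $G_{\mathbb Q}$ which is sufficiently generic at $p$. We prove that every Serre weight in which $\bar r$ occurs in the cohomology of a congruence subgroup of $\mathrm{SL}_n(\mathbb Z)$ is one of those predicted by Herzig. When $\bar r$ is tame at $p$ and has large image, we prove that all the predicted weights occur as soon as one weight does ($n=3$), or as soon as one obvious weight does (any $n$). No lift to characteristic zero is assumed.

## 1 Introduction

Let $n\ge3$ be an integer, $p$ a prime, $\bar r:G_{\mathbb Q}\to \mathrm{GL}_n(\overline{\mathbb F}_p)$ a continuous irreducible representation and $\bar\rho$ its restriction to $G_{\mathbb Q_p}$. Let $K=\prod K_\ell$ be an open subgroup of $\mathrm{GL}_n(\widehat{\mathbb Z})$ with $K_p=\mathrm{GL}_n(\mathbb Z_p)$, and let $Y_K$ be the associated locally symmetric space. The basic example is $\Gamma_1(N)\backslash \mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)$ with $p\nmid N$.

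A Serre weight is an irreducible $\overline{\mathbb F}_p$-representation $\sigma$ of $\mathrm{GL}_n(\mathbb F_p)$. If $\mathfrak m$ is the maximal ideal of the Hecke algebra defined by $\bar r$, the weight part of Serre's conjecture asks for the set
$$W(\bar r,K)=\{\sigma\mid H^*(Y_K,\sigma)_{\mathfrak m}\neq0\}.$$

Ash–Sinnott [AS] and Ash–Doud–Pollack [ADP] predicted some weights of $\bar r$ and tested their predictions for $n=3$. Herzig [Her, Conjecture 6.9] attached an explicit set $W^?(\bar\rho)$ to a tamely ramified $\bar\rho$. He conjectured that it is the set of regular weights in which $\bar r$ occurs.

The analogue for definite unitary groups is known in generic cases. (See [EGH], [LLL], [LLLM], and [BGK] for recent work without genericity.) There the cohomology lies in one degree and lifts to characteristic zero. Both properties fail for $Y_K$.

Le–Le Hung [LL] proved the analogue for $\mathrm{GL}_n$ over imaginary CM fields of large degree, assuming that $\bar r$ has a suitable automorphic lift. They note that the case of $\mathbb Q$ requires local-global compatibility at $p$ for torsion classes. However, the compatibility theorems for non-ordinary torsion classes in [ACC+], [CN] and [Hev] need a CM field with several $p$-adic places. To our knowledge, neither inclusion between $W(\bar r,K)$ and $W^?(\bar\rho)$ was known for any $n\geq3$.

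Here we treat the original case of $\mathbb Q$.

### 1.1 Main theorems

The terms $\delta$-generic and $\mathsf P$-generic are defined in §1.4, obvious weights in Proposition 2.4, and enormous subgroups in §5.

**Theorem 1.1** (Theorem 4.3). *There is an integer $\delta$, depending only on $n$, such that $W(\bar r,K)\subset W^?(\bar\rho^{ss})$ whenever $\bar\rho$ is $\delta$-generic.*

In the next two theorems, $\mathsf P\in\mathbb Z[X_1,\dots,X_n]$ is a certain nonzero polynomial depending only on $n$.

**Theorem 1.2** (Theorem 7.2). *Let $n=3$. Assume that $\bar\rho$ is tame and $\mathsf P$-generic, and that $\bar r(G_{\mathbb Q(\zeta_p)})$ is enormous. If $W(\bar r,K)$ is not empty, then $W(\bar r,K)=W^?(\bar\rho)$.*

**Theorem 1.3** (Theorem 7.3). *Assume that $\bar\rho$ is tame and $\mathsf P$-generic, and that the image of $\bar r$ contains $\mathrm{SL}_n(\mathbb F_p)$. Then each of these statements implies the others.*

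1. *$W(\bar r,K)=W^?(\bar\rho)$.*
2. *$W(\bar r,K)$ contains a weight in the lowest alcove.*
3. *$W(\bar r,K)$ contains an obvious weight.*
4. *For some $\sigma\in W(\bar r,K)$, the cohomology $H^*(Y_K,\sigma)_{\mathfrak m}$ lies in the range of degrees of cuspidal cohomology.*

**Remark 1.4.**

1. The genericity conditions are of the same kind as in [LLL] for Theorem 1.1, and as in [LLLM] and [LL] for the other two. The proportion of tame inertial parameters which satisfy them tends to $1$ with $p$.
2. For $n\geq4$ we do not prove that a nonempty $W(\bar r,K)$ contains an obvious weight. We also do not address whether an odd $\bar r$ occurs in cohomology at all.
3. Like Scholze's construction of $\bar r$ [Sch], our proofs use Arthur's classification for $\mathrm{Sp}_{2n}$ [Art]. Its remaining inputs are supplied by [AGI+] and [HD].

### 1.2 New ideas in this paper

#### 1.2.1 Weight elimination

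The space $Y_K$ contributes to the boundary of a Siegel modular variety. A boundary class in the middle degree is congruent to cusp forms, whose Galois representations are understood at $p$. So one must move a given class into the middle degree.

**(Previous method)** Keep the coefficients at one $p$-adic place, and shift the degree by varying them at the other $p$-adic places [ACC+, §4].

Over $\mathbb Q$ there are no other places.

**(New method)** Tensor the coefficients with an algebraic representation $V_\lambda$ of very unevenly spaced highest weight. Twists of $V_\lambda$ occur in Kostant's formula in every degree. Then remove $V_\lambda$ from the conclusion.

The Siegel variety gives a condition on $\bar\rho\oplus1\oplus\bar\rho^\vee$, up to twist. This yields only some of the linear inequalities which characterize $W^?(\bar\rho)$. We show that any one of these inequalities can be reached in any degree by a suitable choice of $\lambda$ (Lemma 2.2). An induction on the top cohomological degree, as in [LL], then proves Theorem 1.1.

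#### 1.2.2 Existence of weights

Following [GK], [CG] and [LL], we compare the cycles of patched complexes with Breuil–Mézard cycles. This defines an endomorphism of $\mathbb Q[W^?(\bar\rho)]$. The lifting rings are domains [LLLM], so the reduction of each type is an eigenvector.

When $\lambda_1$ is much larger than the other coordinates of $\lambda$, the weight multiplicities of $V_\lambda$ are constant on a large region. One of the eigenvectors is then a positive combination of all of them, and the endomorphism is a scalar (Proposition 2.5). This replaces the chains of explicit deformation rings used in [LL].

The scalar is nonzero if some weight has nonzero cohomology in the cuspidal range only. For $n=3$ this is automatic. For an obvious weight we prove it by another use of Eisenstein congruences, in the spirit of Harder [Har]. Ribet's method [Rib], [BC] turns a class outside the range into large Selmer groups. A twist chosen as in Mazur–Rubin [MR] makes the same groups small. This is what replaces the automorphic lift assumed in [LL].

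### 1.3 Organization of this paper

Section 2 collects the combinatorial and local results. Section 3 constructs the congruences with Siegel cusp forms, and Section 4 deduces weight elimination. Section 5 contains the patching argument. Section 6 bounds the degrees in which an obvious weight occurs. Section 7 completes the proofs of the main theorems.

### 1.4 Notation

Put $d=n(n+1)/2$, $q_0=\lfloor n^2/4\rfloor$ and $l_0=\lfloor (n-1)/2\rfloor$. Then $\dim Y_K=d-1=2q_0+l_0$, and the cuspidal range is $[q_0,q_0+l_0]$.

Let $E/\mathbb Q_p$ be a finite Galois extension, enlarged when necessary, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. A bar denotes reduction modulo $\varpi$.

For a vector $\nu$, let $\Sigma(\nu)$ be the sum of its coordinates, $\|\nu\|$ its sup norm and $\mathrm{Conv}(\nu)$ the convex hull of its permutations. Put $\eta=(n-1,\dots,1,0)$ and $\mathbf 1=(1,\dots,1)$. For a vector $\nu$ and a representation $\rho$, put
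$$\nu^\sharp=(\nu,0,-\nu),\qquad \rho^\sharp=\rho\oplus1\oplus\rho^\vee.$$
For dominant $\lambda$, let $V_\lambda$ be the dual Weyl module over $\mathcal O$ and $m_\lambda(\nu)$ its weight multiplicities.

**Local theory.** The cyclotomic character $\varepsilon$ has Hodge–Tate weight $1$. Its reduction is $\omega$, with Teichmüller lift $\tilde\omega$.

Let $R_{\bar\rho}$ be the universal lifting ring. Let $R^{a,\tau}_{\bar\rho}$ be its reduced $\mathcal O$-flat quotient for potentially semistable lifts with Hodge–Tate weights $a$ and inertial type $\tau$ [Kis]. In dimension $m$ and for regular $a$, it is zero or equidimensional of dimension $1+m^2+m(m-1)/2$. A lift *has type* $(a,\tau)$ if it factors through this quotient. When $\tau$ is multiplicity free, potentially semistable lifts of this type are potentially crystalline.

If $\tilde\omega_f$ is the fundamental character of niveau $f$, the *exponent* of $\tilde\omega_f^{\,e}$ is $e/(p^f-1)\in\mathbb R/\mathbb Z$. Let $x=t_\mu s\in\mathbb Z^m\rtimes\mathfrak S_m$, acting on $\mathbb R^m$. Let $\theta(x)$ be the solution of $p\theta=x(\theta)$, and let $\tau(x)$ be the tame type whose exponents are the coordinates of $\theta(x)$. This is $\tau(s,\mu)$ in [Her] and [LLL]. Let $\Theta(x)$ be the Deligne–Lusztig representation $R_s(\mu)$. Put $x^\sharp=(t_\mu s,1,t_{-\mu}s)$, so that $\tau(x^\sharp)=\tau(x)^\sharp$.

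For an irreducible representation $\Theta$ of $\mathrm{GL}_n(\mathbb F_p)$ over $E$, let $\tau(\Theta)$ be the inertial type of the irreducible representations of $\mathrm{GL}_n(\mathbb Q_p)$ containing $\Theta$.

We call $x$ *$\delta$-generic* if $\delta<|\mu_i-\mu_j|<p-\delta$ for $i\ne j$. We call $\bar\rho$ $\delta$-generic if $\bar\rho^{ss}|_{I_p}\cong\bar\tau(x_0)$ for a $\delta$-generic $x_0$. We fix such an $x_0$, with $\mu_0=x_0(0)$ decreasing. If $x_0$ is $0$-generic and $p\nmid\mathsf P(\mu_0)$, we call $\bar\rho$ *$\mathsf P$-generic*. For suitable $\mathsf P$ this implies $\delta$-genericity.

Herzig's set is
$$W^?=\{F(b_n-(n-1),\dots,b_2-1,b_1)_{\rm reg}\mid F(b_1,\dots,b_n)\in \mathrm{JH}(\bar\Theta(x_0))\}.$$
Here $F(b)$ has highest weight $b$, and $F(b)_{\rm reg}$ is the regular Serre weight whose highest weight is congruent to $b$ modulo $p-1$.

**Convention.** A quantity is *bounded* if it is bounded in terms of $n$ alone. An element $x$ is *near* $x_0$ if $\|x(0)-\mu_0\|$ is bounded. We always assume that $\bar\rho$ is $\delta$-generic, where $\delta$ is large compared with the finitely many bounds which arise. In particular $p$ is large. For bounded $\lambda$, the representation $\bar V_\lambda$ is then irreducible and of dimension prime to $p$.

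**Global theory.** Put
$$Y_K=\mathrm{GL}_n(\mathbb Q)^+\backslash\big(\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)\times \mathrm{GL}_n(\mathbb A^\infty)/K\big).$$
Define $X_K$ in the same way with $\mathrm{GL}_n(\mathbb Q)$ in place of $\mathrm{GL}_n(\mathbb Q)^+$.

Let $S\ni p$ be a finite set of primes outside which $K$ is maximal and $\bar r$ is unramified. Let $\mathbb T^S$ be the spherical Hecke algebra over $\mathcal O$ away from $S$. A representation $r$ is *attached* to a homomorphism from $\mathbb T^S$ if, for arithmetic Frobenius elements,
$$\det(1-X\,r(\mathrm{Frob}_\ell))=\sum_i(-1)^i\ell^{i(i-1)/2}T_{\ell,i}X^i\qquad(\ell\notin S).$$
Taking $r=\bar r$ defines $\mathfrak m$. We write $c$ for a complex conjugation.

The involution of $Y_K$ over $X_K$ splits the cohomology into two parts. We fix a sign $\varsigma$ and write $H^i(K,V)$ for the $\varsigma$-part of $H^i(Y_K,V)_{\mathfrak m}$. It is enough to prove each result for both signs.

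We call $K$ *small* if it lies in the principal congruence subgroup of level $\ell\ell'$ for two distinct primes. Taking $\ell,\ell'$ to be primitive roots modulo $p$, we see that every $K$ has a small normal subgroup of index prime to $p$. So the cohomology at any level is a direct summand of the cohomology at a small level.

## 2 Serre weights and local lifting rings

This section is local. Its new points are Lemma 2.2 and Propositions 2.5 and 2.9. Propositions 2.4, 2.6 and 2.8 record what we need from the literature.

### 2.1 Some auxiliary weights

**Definition 2.1.** A strictly decreasing $a\in\mathbb Z^n$ is *separated* if $\sum c_ia_i\ne0$ for every nonzero $(c_i)\in\{0,\pm1,\pm2\}^n$. For such $a$, put
$$e(a)=\#\{i\le j\mid a_i+a_j<0\}.$$

Let $\mathcal E$ be the set of decreasing $a$ with $\{|a_i|\}=\{3,3^2,\dots,3^n\}$. These vectors are separated. If the negative coordinates of $a\in\mathcal E$ are the $-3^t$ with $t\in J$, then $e(a)=\sum_{t\in J}t$.

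**Lemma 2.2.** *Let $0<f<n$ and $0\le e\le d$. There is $a\in\mathcal E$ with $e(a)=e$ and the following property. If $\Sigma(z)=\Sigma(a)$ and $z^\sharp\in\mathrm{Conv}(a^\sharp)$, then $\sum_{i\in I}z_i\le a_1+\dots+a_f$ whenever $|I|=f$.*

*Proof.* The sum of any $m$ coordinates of $z^\sharp$ is at most the sum of the $m$ largest coordinates of $a^\sharp$. We use this for three kinds of sets $J$.

- If $J\subset\{1,\dots,n-f\}$, we get the assertion directly.
- If $|J|=n-f$, we get $\sum_{i\in I}z_i-\sum_{i\notin I}z_i\le\sum_{i\le f}a_i-\sum_{i>f}a_i$.
- If $J\supset\{f+1,\dots,n\}$, we get $-\sum_{i\notin I}z_i\le-\sum_{i>f}a_i$.

In the last two cases, add $\Sigma(z)=\Sigma(a)$. The values of $\sum_{t\in J}t$ in the three cases fill the intervals
$$\Big[0,\tbinom{n-f+1}2\Big],\qquad \Big[\tbinom{n-f+1}2,\ d-\tbinom{f+1}2\Big],\qquad \Big[d-\tbinom{f+1}2,\ d\Big].\qquad\square$$

**Lemma 2.3.** *There is a dominant weight $\lambda_*$, depending only on $n$, with these properties.*

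1. *For each $0\le j\le d$ there is an even $k_j$ such that $a=\lambda_*+\eta+(k_j+1)\mathbf 1$ is separated and $e(a)=d-j$.*
2. *There is $\nu_*$ such that $m_{\lambda_*}(\nu_*+\nu)$ is a positive constant for all $\nu\in\mathbb Z^n$ with $\Sigma(\nu)=0$ and $\|\nu\|\le n$.*

*Proof.* Take $\lambda_*+\eta=M(3^t,3^{n-1},\dots,3)$ with $M$ and $t$ large. As $k$ increases, $e(\lambda_*+\eta+(k+1)\mathbf 1)$ falls from $d$ to $0$ in steps of one. The steps are at least $M/2$ apart, and at most $5^n$ values of $k$ fail to give a separated vector. This proves 1.

Write $\lambda=\lambda_*$. Suppose that $\Sigma(\nu)=\Sigma(\lambda)$ and $\nu_i\ge\lambda_2$ for all $i$. Deleting the first row is a bijection from the semistandard tableaux of shape $\lambda$ and content $\nu$ to all semistandard tableaux of shape $(\lambda_2,\dots,\lambda_n)$ in the letters $2,\dots,n$. Indeed, each letter occurs at most $\lambda_2$ times in the latter. So $m_\lambda$ is constant on this region. For large $t$ we can choose $\nu_*$ with sum $\Sigma(\lambda)$ and all coordinates at least $\lambda_2+n$. $\square$

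### 2.2 Tame types and Serre weights

We call $x$ *admissible* if $x^{-1}x_0\in\mathrm{Adm}(\eta)$. Admissible and permissible sets agree for $\mathrm{GL}_n$ [HN], so this means that
$$x_0(v)-x(v)\in\mathrm{Conv}(\eta)\quad\text{for all }v=(1,\dots,1,0,\dots,0),\ \text{including }v=0.\tag{2.1}$$

**Proposition 2.4.** *Let $x$ be near $x_0$ and let $\lambda$ be bounded.*

1. *$\Theta(x)$ is the unique irreducible $\Theta$ with $\tau(\Theta)\cong\tau(x)$, and*
$$[\bar V_\lambda\otimes\bar\Theta(x)]=\sum_\nu m_\lambda(\nu)[\bar\Theta(t_\nu x)].$$
*For $\sigma\in\mathrm{JH}(\bar\Theta(x))$, the representation $\bar V_\lambda\otimes\sigma$ is semisimple.*
2. *$\mathrm{JH}(\bar\Theta(x))$ meets $W^?$ if and only if $x$ is admissible.*
3. *A constituent of $\bar\Theta(x)$ outside $W^?$ is a constituent of $\bar\Theta(x')$ for some non-admissible $x'$ near $x_0$.*
4. *For $w\in\mathfrak S_n$, exactly one element of $W^?$ occurs in $\bar\Theta(t_{-w\eta}x_0)$, and it occurs once. These are the* obvious *weights. They include all elements of $W^?$ in the lowest alcove, such as $F(\mu_0-\eta)$.*
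5. *$W^?$ can be ordered so that each $\sigma\in W^?$ is the largest element of $W^?\cap\mathrm{JH}(\bar\Theta(x_\sigma))$ for some admissible $x_\sigma$.*
6. *For admissible $x$, let $u(x)\in\mathbb Z[W^?]$ be the part of $[\bar\Theta(x)]$ supported on $W^?$. Put $u(x)=0$ for all other $x$. Then $u_*=\sum_\mu u(t_\mu s)$ is independent of $s$.*

*Proof.* For 1, see [LLL, §2.3] and the Deligne–Lusztig character formula. Semisimplicity follows from the linkage principle, because the highest weight of $\sigma$ is deep in its alcove [LLLM, §2.3].

Statements 2, 3 and 4 are in [LLL, §4] and [LLLM, §§2.3, 2.6]. In the notation of [LLLM], if the constituent in 3 is $F_{(\tilde w,\kappa)}$, one of the elements $x'=t_\kappa w\tilde w_h\tilde w$, $w\in\mathfrak S_n$, works. For 5, order the weights by their defect [LLLM, §8.6].

By Jantzen's generic decomposition pattern [LLL, §4.1], the multiplicity of $F_{(\tilde w,\kappa)}$ in $\bar\Theta(x)$ depends only on $\tilde w$ and $x^{-1}(\kappa)$. For fixed $s$, the map $\mu\mapsto(t_\mu s)^{-1}(\kappa)$ is a bijection of $\mathbb Z^n$. This gives 6. $\square$

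Put $u'(x)=\sum_\nu m_{\lambda_*}(\nu)u(t_\nu x)$. This vanishes unless $x$ is near $x_0$. In that case it is the part of $[\bar V_{\lambda_*}\otimes\bar\Theta(x)]$ supported on $W^?$.

**Proposition 2.5.** *The vectors $u'(x)$ span $\mathbb Q[W^?]$. An endomorphism of $\mathbb Q[W^?]$ which has every nonzero $u'(x)$ as an eigenvector is a scalar.*

*Proof.* Convolution with $m_{\lambda_*}$ is injective on finitely supported functions on $\mathbb Z^n$, since Laurent polynomials form a domain. So a linear form killing all $u'(x)$ kills all $u(x)$. It is then zero by Proposition 2.4(5).

Put $\mu_*=\mu_0-\eta-\nu_*$. If $u(t_{\nu+\mu_*})\ne0$, then $\Sigma(\nu-\nu_*)=0$ and $\|\nu-\nu_*\|\le n$ by (2.1). By Lemma 2.3, $u'(t_{\mu_*})$ is therefore a positive multiple of $u_*$. So $u_*$ is an eigenvector, with eigenvalue $m_*$ say. On the other hand,
$$\sum_xu'(x)=n!\,(\operatorname{rank}V_{\lambda_*})\,u_*.$$
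Hence, for each $m\ne m_*$, the sum of those $u'(x)$ which have eigenvalue $m$ is zero. These vectors have nonnegative coordinates, so they all vanish. $\square$

### 2.3 Local lifting rings

**Proposition 2.6.** *Let $m$ and $a\in\mathbb Z^m$ be bounded, with the $a_i$ distinct. Let $\bar\varrho$ be an $m$-dimensional representation of $G_{\mathbb Q_p}$ over $\mathbb F$. There is a bounded $\delta'$ for which the following statements hold.*

1. *If $\bar\varrho$ has a lift of type $(a,\tau)$ with $\tau$ tame, every exponent of $\bar\varrho^{ss}|_{I_p}$ is within $\|a\|/(p-1)$ of an exponent of $\tau$.*
2. *Let $x$ be $\delta'$-generic, and let $\bar\varrho^{ss}|_{I_p}\cong\bar\tau(x')$ with $\|x'(0)-x(0)\|$ bounded. If $\bar\varrho$ has a lift of type $(a,\tau(x))$, then $x'(0)-x(0)\in\mathrm{Conv}(a)$.*
3. *If $x$ is $\delta'$-generic and $\bar\varrho|_{I_p}\cong\bar\tau(t_ax)$, then $R_{\bar\varrho}^{a,\tau(x)}$ is a power series ring over $\mathcal O$.*

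*Proof.* 1. This is the argument of Enns [En]. Twist so that the weights lie in $[0,h]$, with $h=2\|a\|$. After an unramified extension, the mod $\varpi$ Breuil–Kisin module with descent data has a filtration whose graded pieces have rank one and height at most $h$. Each character of $\bar\varrho^{ss}$ comes from one of them. The solutions of its Frobenius equation have valuation $v\in[0,h/(p-1)]$, and tame inertia acts on an element of valuation $v$ with exponent $v$. The descent data contribute a character of $\tau$. Now undo the twist.

2. We may assume that $x(0)$ is decreasing and, after changing the lattice, that $\bar\varrho$ is semisimple. By [LLLM, Corollary 5.5.8], $\bar\tau(x')\cong\bar\tau(x'')$ with $x^{-1}x''\in\mathrm{Adm}(a)$. In particular $x''(0)-x(0)\in\mathrm{Conv}(a)$. Both $\theta(x')$ and $\theta(x'')$ are within $O(1/p)$ of $\theta(x)$, and they agree modulo $\mathbb Z^m$ up to order. Genericity forces $\theta(x')=\theta(x'')$, and hence $x'=x''$.

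3. The representation $\bar\varrho$ is a sum of representations induced from characters of unramified extensions. Lifting these characters shows that the ring is nonzero. By [LLLM, Proposition 7.4.1], up to smooth maps its special fibre is closed in the part of the Schubert union for $\mathrm{Adm}(a)$ which satisfies the monodromy condition. Our point lies in the open cell of the translation $x^{-1}t_ax$ [LLLM, §5.5]. On that cell the condition defines an affine space of dimension $m(m-1)/2$ [LLLM, Theorem 4.2.4]. So the special fibre is a quotient of a power series ring of the same dimension. Flatness finishes the proof. $\square$

**Lemma 2.7.** *Fix $\delta'$. If $x$ is $\delta$-generic for large enough $\delta$, then $(t_{b\mathbf 1}x)^\sharp$ is $\delta'$-generic for some even $b$.*

*Proof.* Let $\mu=x(0)$. The inequalities $|\mu_i+b|<(p-\delta')/2$ hold for all $b$ in an interval of length greater than $\delta-\delta'$. It remains to avoid $|\mu_i+b|\le\delta'$ and $|\mu_i+\mu_j+2b|\le\delta'$. This excludes at most $(n+n^2)(2\delta'+1)$ values. $\square$

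**Proposition 2.8.** *There is a nonzero polynomial $\mathsf P$, depending only on $n$, such that the following hold for tame $\mathsf P$-generic $\bar\rho$. For $x$ near $x_0$, write $R(x)=R_{\bar\rho}^{\lambda_*+\eta,\tau(x)}$.*

1. *There is an injective linear map $Z$ from $\mathbb Q[W^?]$ to the rational cycles on $\operatorname{Spec}R_{\bar\rho}/\varpi$ such that $[R(x)/\varpi]=Z(u'(x))$.*
2. *The special fibre of each irreducible component of $\operatorname{Spec}R(x)$ has cycle proportional to $Z(u'(x))$.*

*Proof.* 1. By [LLLM, Corollary 8.5.2], the Breuil–Mézard formula holds for the weights $\eta$ and $\lambda_*+\eta$ and tame types, with effective cycles $Z(\sigma)$. The ring $R_{\bar\rho}^{\eta,\tau(x')}$ vanishes for non-admissible $x'$ near $x_0$ [LLL]. By Proposition 2.4(3), only weights in $W^?$ contribute.

By [LLLM, Theorem 7.4.2 and Proposition 7.4.7], the support of $[R^{\eta,\tau(x)}_{\bar\rho}/\varpi]$ consists of the branches at $\bar\rho$ of the Emerton–Gee components indexed by $W^?\cap\mathrm{JH}(\bar\Theta(x))$. Each of these components has such a branch. By Proposition 2.4(5), the cycles $Z(u(x_\sigma))$ are linearly independent. So $Z$ is injective.

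2. The ring $R(x)$ descends to $W(\mathbb F)$, where it is zero or a domain [LLLM, Theorem 7.3.2]. So the inertia group of $E/\mathbb Q_p$ permutes the components of $\operatorname{Spec}R(x)$ transitively. It acts trivially on the special fibre. $\square$

**Proposition 2.9.** *Let $a=\lambda+\eta+(k+1)\mathbf 1$ be bounded and separated, $\tau$ a tame type, and $\psi$ an unramified character of $G_{\mathbb Q_p}$. Let $R'$ be the largest quotient of $R_{\bar\rho}$ over which $(\rho^{\rm univ}\otimes\psi\varepsilon^{k+1}\tilde\omega^b)^\sharp$ has type $(a^\sharp,(\tau\tilde\omega^b)^\sharp)$ for all even $b$.*

1. *$\dim R'/\varpi\le n^2+n(n-1)/2$.*
2. *If $\det\bar\rho|_{I_p}=\omega^{\Sigma(\lambda+\eta)}\det\bar\tau$, every $\overline{\mathbb Q}_p$-point of $R'$ has type $(\lambda+\eta,\tau)$.*

*Proof.* 1. Put $B=(R'/\varpi)_{\rm red}$, and let $\rho'$ be the twist of $\rho^{\rm univ}$ for $b=0$, taken over $B$. The mod $\varpi$ fibre of the potentially semistable Emerton–Gee stack is an algebraic stack [EG, §4.8]. Formal objects of an algebraic stack are effective, and so are their automorphisms. Hence $\rho'^\sharp$ comes from a projective étale $(\varphi,\Gamma)$-module with coefficients in $B$, and so does its involution $(-1,1,1)$.

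The $-1$ eigenspace gives a map $\operatorname{Spec}B\to\mathcal X_n$ to the Emerton–Gee stack. As $B$ is reduced, this map factors through $\mathcal X_{n,\rm red}$, which has dimension $n(n-1)/2$ [EG, Theorem 1.2.1]. The lifting ring is versal to $\mathcal X_n$ of relative dimension $n^2$ [EG, §3.6]. This proves the bound.

2. Let $\rho$ be a point. Then $\rho\otimes\psi\varepsilon^{k+1}$ is potentially semistable, of type $(a',\tau')$ say. Choose an even $b$ such that $\tau'\tilde\omega^{2b}$ and $\tau^\vee$ have no common character. From $(\tau'\tilde\omega^b)^\sharp\cong(\tau\tilde\omega^b)^\sharp$ we get $\tau'\cong\tau$. The coordinates of $a'$ are $\pm a_1,\dots,\pm a_n$, and the determinant gives $\Sigma(a')\equiv\Sigma(a)\pmod{p-1}$. Since $a$ is bounded and separated, all signs are $+$. $\square$

## 3 Degree shifting and local-global compatibility

Our aim here is Theorem 3.6, a form of local-global compatibility at $p$ for torsion classes.

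### 3.1 Preliminaries on locally symmetric spaces

**Theorem 3.1.** *Suppose that $\mathfrak m$ occurs in cohomology at level $K$.*

1. *Let $\mathbb T(K)$ be the closure of the image of $\mathbb T^S$ in $\prod_{i,V}\operatorname{End}H^i(K,V)$, where $V$ runs over the finite smooth $\mathcal O[K_S]$-modules. There is an ideal $I$ of bounded nilpotence degree and a lift of $\bar r$ attached to $\mathbb T^S\to\mathbb T(K)/I$.*
2. *After localization at $\mathfrak m$, cohomology and compactly supported cohomology agree, and rational cohomology is cuspidal.*
3. *The two eigenspaces of $\bar r(c)$ have dimensions differing by at most one.*

*Proof.* For constant coefficients at any small level, 1 is [Sch, Corollary 5.4.4]. General $V$ follow, because a product of $d$ endomorphisms of the cohomology complex which vanish on cohomology is zero in the derived category [KT, §2]. Statement 2 follows from the existence of Galois representations for the Levi subgroups; see [Sch, §5.4], [NT, §4] and [FS]. Statement 3 is [CLH]. $\square$

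Let $\tilde X$ be the locally symmetric space of $\mathrm{Sp}_{2n}$ at a neat level. It has complex dimension $d$. A maximal ideal $\tilde{\mathfrak m}$ of its Hecke algebra is *generic* if, at some odd unramified prime $\ell\neq p$, no two of the $2n+1$ eigenvalues of its Satake parameter have ratio $\ell$.

**Theorem 3.2.** *Let $p>2n$ and let $\tilde{\mathfrak m}$ be generic. For coefficients $V$ given by a finitely generated $\mathcal O$-module with a continuous action of the level at $p$, we have $H^i(\tilde X,V)_{\tilde{\mathfrak m}}=0$ for $i<d$ and $H^i_c(\tilde X,V)_{\tilde{\mathfrak m}}=0$ for $i>d$.*

*Proof.* At principal level, $\tilde X$ is a component of a Shimura variety for $\mathrm{GSp}_{2n}$. So the case $V=\mathbb F$ is [YZ, Theorem 1.5]. The general case follows from the Hochschild–Serre spectral sequence and duality. $\square$

**Theorem 3.3.** *Let $\Pi$ be a cuspidal automorphic representation of $\mathrm{Sp}_{2m}(\mathbb A)$ with regular integral infinitesimal character $a$. There is a semisimple self-dual representation $r_\Pi$ of $G_{\mathbb Q}$, of dimension $2m+1$, matching the Satake parameters of $\Pi$.*

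*Suppose that at some unramified $\ell$ no two eigenvalues have ratio $\ell$. Then $r_\Pi$ is pure of weight $0$, and potentially semistable at $p$ with Hodge–Tate weights $a^\sharp$. At every prime, including $p$, its inertial type is that of the parameter of the supercuspidal support of $\Pi$.*

*Proof.* Apply [BLGGT, Theorem 2.1.1] and [Car] to the cuspidal constituents of the Arthur parameter [Art]. The extra hypothesis makes the Arthur $\mathrm{SL}_2$ trivial. Compatibility with supercuspidal support is in [Mou]. $\square$

### 3.2 Congruences with Siegel cusp forms

**Definition 3.4.** An *auxiliary character* is a character $\psi:G_{\mathbb Q}\to\mathcal O^\times$ of finite order prime to $p$ such that:

- $\psi$ is unramified at $p$ and $\psi(c)=\varsigma$;
- for some prime $\ell_0$ at which $\bar r$ is unramified, $|\psi(I_{\ell_0})|$ has a prime factor not dividing $2(p-1)|\bar r(G_{\mathbb Q})|$.

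Such characters clearly exist. For the rest of this section we fix the following data.

- A bounded dominant $\lambda$ and a bounded even $k$ such that $a=\lambda+\eta+(k+1)\mathbf 1$ is separated. Put $j=d-e(a)$.
- A lattice $L$ in an irreducible representation $\Theta$ of $\mathrm{GL}_n(\mathbb F_p)$, with $H^j(K,V_\lambda\otimes L)\neq0$.
- A complete Noetherian local $\mathcal O$-algebra $B$ with residue field $\mathbb F$, a local homomorphism to $B$ from the Hecke algebra of $H^j(K,V_\lambda\otimes L)$, and an attached lift $r$ of $\bar r$.
- An even integer $b$, an auxiliary character $\psi$, and a finite order character $\chi:G_{\mathbb Q}\to1+\mathfrak m_B$ unramified at $p$.

Put
$$r'=r\otimes\chi\psi\varepsilon^{k+1}\tilde\omega^b,\qquad\tau'=\tau(\Theta)\tilde\omega^b.$$
We may assume that $K$ is small. Let $S'$ consist of $S$ and the primes ramified in $\psi$ or $\chi$.

**Proposition 3.5.** *There are a reduced finite flat local $\mathcal O$-algebra $A$, a pseudocharacter $T:G_{\mathbb Q,S'}\to A$ of dimension $2n+1$, and a homomorphism $A\to B$ with these properties.*

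1. *$T$ maps to $\operatorname{tr}r'^\sharp$.*
2. *At each $\overline{\mathbb Q}_p$-point of $A$, the semisimple representation with trace $T$ is self-dual, pure of weight $0$, and of type $(a^\sharp,\tau'^\sharp)$ at $p$.*

*Suppose also that, for $q$ in a set of primes different from $p$ and unramified in $\psi$ and $\chi$, the group $K_q$ is normal of $p$-power index in the Iwahori subgroup. Suppose that the homomorphism to $B$ extends to the diamond operators at these primes. Then:*

3. *If $\gamma\in I_q$ maps to $u\in\mathbb F_q^\times$, each diamond operator $\mathrm{diag}(1,\dots,u,\dots,1)$ is a root of the characteristic polynomial of $r'^\sharp(\gamma)$.*

*Proof.* **Twisting.** Let $K'\subset K$ be cut out by the triviality of $\psi$ and $\chi$ on the determinant. Since the arithmetic groups lie in $\mathrm{SL}_n$, the cover $Y_{K'}\to Y_K$ is trivial. So pullback is split injective.

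Multiplication by a character of the determinant twists the attached Galois representation. It twists the coefficients by the $p$-component of the character, and it multiplies $\varsigma$ by the sign of the character. We apply this to $\chi\psi\varepsilon^k\tilde\omega^b$, taking $\chi$ with values in the group ring of its image. Put
$$V=V_{\lambda+k\mathbf 1}\otimes L',\qquad L'=L\otimes[\det]^b.$$
We obtain a homomorphism to $B$ from the Hecke algebra of $H^j(X_{K'},V)_{\mathfrak m'}$, where $\mathfrak m'$ is the twisted ideal. The representation $r'\otimes\varepsilon^{-1}$ is attached to it.

Let $\tilde{\mathfrak m}$ be the pullback of $\mathfrak m'$ under the unnormalized Satake transform for the Siegel parabolic $P=\mathrm{GL}_n\ltimes U$. It corresponds to $\bar r'^\sharp$.

This representation is multiplicity free, and $\tilde{\mathfrak m}$ is generic. To see the latter, take $g=g_pg_0$, where $g_p\in I_p$ generates tame inertia and $g_0\in I_{\ell_0}$ is such that $\psi(g_0)$ has the prime order of Definition 3.4. The ratio of two eigenvalues of $\bar r'^\sharp(g)$ differs from $\omega(g)$. Within one summand this follows from the genericity of $\bar\rho$, and between summands from the order of $\psi(g_0)$. Now apply Chebotarev's theorem.

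**Shifting the degree.** Let $N$ be the exact level of $K'$. Let $\tilde K$ consist of the elements of $\mathrm{Sp}_{2n}(\widehat{\mathbb Z})$ which modulo $Np$ lie in $P$ and have Levi component in the image of $K'$. It is neat, and $\tilde K_p$ acts on $L'$. Let $\tilde V$ be the dual Weyl module of $\mathrm{Sp}_{2n}$ with infinitesimal character $a$.

The groups $H^i(U(\mathbb Z_p),\tilde V)$ are obtained by extension of scalars from finitely generated abelian groups independent of $p$. They are therefore torsion free, $p$ being large. By Kostant's theorem, after inverting $p$ the $i$th group is $\bigoplus V_{a'-\eta-\mathbf 1}[1/p]$. Here $a'$ runs over the decreasing rearrangements of the vectors $(\pm a_1,\dots,\pm a_n)$ with $e(a')=i$.

The sums $\Sigma(a')$ are distinct modulo $p-1$. So one isotypic component of $R\Gamma(U(\mathbb Z_p),\tilde V)$ for the central $\mu_{p-1}\subset\mathrm{GL}_n(\mathbb Z_p)$ is a lattice in $V_{\lambda+k\mathbf 1}[1/p]$, placed in degree $e(a)$. Such lattices are unique up to scaling. Thus $V_{\lambda+k\mathbf 1}[-e(a)]$ is a direct summand of this complex.

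The Borel–Serre boundary $\partial\tilde X$ has an open subset $X^P$ which is a torus bundle over $X_{K'}$, and
$$R\Gamma(X^P,\tilde V\otimes L')=R\Gamma\big(X_{K'},R\Gamma(U(\mathbb Z_p),\tilde V)\otimes L'\big).$$
The same holds with compact supports. (See [Sch, §5.2] and [NT, §3], and compare [ACC+, §4.2].) We get maps
$$H^j_c(X_{K'},V)\to H^d(\partial\tilde X,\tilde V\otimes L')\to H^j(X_{K'},V).$$
The second is Hecke equivariant through the Satake transform, and the composite forgets supports. By Theorems 3.1(2) and 3.2, the module
$$H=H^d(\tilde X,\tilde V\otimes L')_{\tilde{\mathfrak m}}$$
is torsion free and surjects onto $H^j(X_{K'},V)_{\mathfrak m'}$. This surjection also commutes with the diamond operators.

**Cuspidality.** By [FS], a non-cuspidal eigensystem in $H[1/p]$ is induced from a cuspidal representation of a proper Levi subgroup, with infinitesimal character Weyl-conjugate to $a$. Each factor has a Galois representation, by [Sch] and Theorem 3.3. The constituents of $\bar r'^\sharp$ then force the Levi subgroup to be $\mathrm{GL}_n$. Clozel's purity lemma [Clo, Lemme 4.9] gives $a'_1+a'_n=a'_2+a'_{n-1}$ for one of the vectors $a'$ above. This is impossible, since $a$ is separated and $n\ge3$.

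So $H[1/p]$ is cuspidal. The algebra $A$ generated by the Hecke and diamond operators on $H$ is therefore reduced. Theorem 3.3 and Chebotarev's theorem give $T$ and statement 1.

**Inertial types.** If $\Pi$ contributes to $H$, then $\Pi_p$ contains the representation $L'[1/p]^\vee$ of $\tilde K_p$. By [MP, Proposition 6.7], so does its Jacquet module along $U$, as a representation of $\mathrm{GL}_n(\mathbb Z_p)$. Theorem 3.3 now gives 2.

In the same way, suppose that $\Pi_q$ contains the character $(\xi_1,\dots,\xi_n)$ of the Iwahori subgroup. Then the eigenvalues of $r_\Pi(\gamma)$ are $1$ and the $\xi_i(u)^{\pm1}$. So the relation in 3 holds in the reduced ring $A$, and hence in $B$. $\square$

Write $r_1,r_2,r_3$ for the summands of $r'^\sharp$, with $r_2=1$ and the other two in either order. By [BC, Theorem 1.4.4], $T$ is the trace of a semisimple representation over $A[1/p]$ in which the image of $A[G_{\mathbb Q}]$ is an algebra of block matrices. Its $(\alpha,\beta)$ block consists of all matrices with entries in a finitely generated $A$-module $A_{\alpha\beta}\subset A[1/p]$, and
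$$A_{\alpha\alpha}=A,\qquad A_{\alpha\gamma}A_{\gamma\beta}\subset A_{\alpha\beta}.$$
By [BC, Proposition 1.5.1], $A_{\alpha\beta}A_{\beta\alpha}$ maps to zero in $B$ for $\alpha\ne\beta$, and the diagonal blocks over $B$ are conjugate to the $r_\alpha$.

**Theorem 3.6.**

1. *The restriction of $r'^\sharp$ to $G_{\mathbb Q_p}$ has type $(a^\sharp,\tau'^\sharp)$.*
2. *For $\{\alpha,\beta,\gamma\}=\{1,2,3\}$ there is a $B$-linear injection*
$$\operatorname{Hom}_A(A_{\alpha\beta}/A_{\alpha\gamma}A_{\gamma\beta},B)\hookrightarrow H^1(G_{\mathbb Q,S'},\operatorname{Hom}(r_\beta,r_\alpha)).$$
*The deformation of $r'^\sharp$ to $B[X]/(X^2)$ defined by a class in its image also has type $(a^\sharp,\tau'^\sharp)$ at $p$.*

*Proof.* Let $\mathcal A$ be the graded $A$-subalgebra of $A[1/p][t_1^{\pm1},t_2^{\pm1},t_3^{\pm1}]$ generated by the $A_{\alpha\beta}t_\alpha/t_\beta$. Multiplying the $(\alpha,\beta)$ block by $t_\alpha/t_\beta$ gives a representation over $\mathcal A$.

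On a factor field of $A[1/p]$, semisimplicity shows that $A_{\alpha\beta}$ vanishes exactly when $A_{\beta\alpha}$ does. Hence every $\overline{\mathbb Q}_p$-point of $\mathcal A$ gives a conjugate of one of the representations in Proposition 3.5(2).

Let $\widehat{\mathcal A}$ be the completion at the ideal generated by $\mathfrak m_A$ and the elements of nonzero degree. It is reduced and $\mathcal O$-flat. So the representation over $\widehat{\mathcal A}$ has type $(a^\sharp,\tau'^\sharp)$.

The parts of $\mathcal A$ in degrees $1$ and $t_\alpha/t_\beta$ are $A$ and $A_{\alpha\beta}$. Given $f$ in the source of the map in 2, send these parts to $B[X]/(X^2)$ by $A\to B$ and by $Xf$, and send all other degrees to zero. This is a ring homomorphism, because a monomial in the generators decomposes into paths and cycles on $\{1,2,3\}$. It gives the required deformation, and $f=0$ gives statement 1.

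If the class is zero, the extension of $r_\beta$ by $r_\alpha$ splits. The $(\alpha,\beta)$ block then acts on it as zero, so $f=0$. (Compare [BC, Theorem 1.5.5].) $\square$

## 4 Weight elimination

We now prove Theorem 1.1. Only the case $B=\mathbb F$, $\chi=1$ of Theorem 3.6 is used.

**Lemma 4.1.** *Let $H^*$ be a cohomological $\delta$-functor on finite $\mathbb F[\mathrm{GL}_n(\mathbb F_p)]$-modules which vanishes in large degrees. Let $\Theta$ be irreducible. Suppose that $j$ is the largest degree such that $H^j(\bar V_\lambda\otimes\sigma')\ne0$ for some $\sigma'\in\mathrm{JH}(\bar\Theta)$. Then $\Theta$ has a lattice $L$ for which $j$ is the largest degree with $H^j(\bar V_\lambda\otimes\bar L)\ne0$.*

*Proof.* Take for $L$ a nonzero image in $\Theta$ of the projective cover of $\sigma'$ over $\mathcal O$. Then $\bar L$ surjects onto $\sigma'$. Apply the long exact sequence. $\square$

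For the functor $H^*(K,-)$, the conclusion and Nakayama's lemma give $H^j(K,V_\lambda\otimes L)\neq0$.

**Lemma 4.2.** *If $H^*(K,\sigma)\ne0$, then $\sigma\in\mathrm{JH}(\bar\Theta(x))$ for some $x$ near $x_0$.*

*Proof.* Write $V=V_{\lambda_*}$. The weight $\sigma$ is a direct summand of $\bar V\otimes\bar V^\vee\otimes\sigma$. So $H^*(K,\bar V\otimes\sigma')\ne0$ for some constituent $\sigma'$ of $\bar V^\vee\otimes\sigma$. If $\mathcal P$ is the projective cover of $\sigma'$, then $\operatorname{Hom}(V\otimes\mathcal P,\sigma)\ne0$. Hence some irreducible constituent $\Theta$ of $\mathcal P[1/p]$ satisfies
$$\sigma\in\mathrm{JH}(\bar V\otimes\bar\Theta),\qquad\sigma'\in\mathrm{JH}(\bar\Theta).$$
By Lemma 4.1, $H^j(K,V\otimes L)\neq0$ for some $j$ and some lattice $L\subset\Theta$.

Apply Theorem 3.6 with $k=k_j$, and then Proposition 2.6(1). Put $\theta^0=\theta(x_0)$ and $\beta=b/(p-1)$. For every even $b$, each $\theta^0_i+\beta$ is within $O(1/p)$ of $0$ or of $\pm(\theta+\beta)$, for an exponent $\theta$ of $\tau(\Theta)$. The cases $0$ and $-(\theta+\beta)$ can occur for only a bounded number of $b$ modulo $p-1$. So each $\theta^0_i$ is within $O(1/p)$ of an exponent of $\tau(\Theta)$.

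By genericity these $n$ exponents are distinct, so they are all the exponents. Lift them to a vector $\theta=\theta^0+O(1/p)$. They are permuted by multiplication by $p$, so $p\theta=x(\theta)$ for some $x$. Subtracting $p\theta^0=x_0(\theta^0)$ shows that $x$ is near $x_0$. Proposition 2.4(1) gives $\Theta=\Theta(x)$ and then the lemma. $\square$

**Theorem 4.3.** *If $\bar\rho$ is $\delta$-generic and $H^*(K,\sigma)\ne0$, then $\sigma\in W^?$.*

*Proof.* Suppose not. By Lemma 4.2 and Proposition 2.4(3), $\sigma\in\mathrm{JH}(\bar\Theta(x))$ for a non-admissible $x$ near $x_0$.

The action of the operators $T_{\ell,n}$ gives $\Sigma(\mu_0-x(0))\equiv\Sigma(\eta)\pmod{p-1}$. By nearness this is an equality. The failure of (2.1) therefore provides a vertex $v$ and a set $I$, of size $0<f<n$, such that
$$\xi(x_0(v)-x(v))>\eta_1+\dots+\eta_f,\qquad\text{where }\xi(z)=\sum_{i\in I}z_i.\tag{4.1}$$

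Let $h=2\max_{a\in\mathcal E}\|a-\eta-\mathbf 1\|$. For $t\ge0$, let $\mathcal S_t$ be the union of the sets $\mathrm{JH}(\bar\Theta(t_\nu x))$ with
$$\Sigma(\nu)=0,\qquad\xi(\nu)\le0,\qquad\|\nu\|\le th.$$
Let $j_t$ be the largest degree in which a member of $\mathcal S_t$ has cohomology. As $0\le j_0\le j_1\le\dots\le d-1$, we have $j_t=j_{t+1}=j$ for some $t<d$. Choose $\nu$ as in the definition of $\mathcal S_t$, and $\kappa\in\mathrm{JH}(\bar\Theta(t_\nu x))$ with $H^j(K,\kappa)\ne0$.

Take $a$ from Lemma 2.2 with $e(a)=d-j$, and put $\lambda=a-\eta-\mathbf 1$. Choose $w\in\mathfrak S_n$ with $\xi(w\lambda)=\lambda_1+\dots+\lambda_f$, and put $x'=t_{\nu-w\lambda}x$.

By Proposition 2.4(1), all constituents of $\bar V_\lambda\otimes\bar\Theta(x')$ lie in $\mathcal S_{t+1}$. Moreover $\kappa$ is a direct summand of $\bar V_\lambda\otimes\sigma'$ for some $\sigma'\in\mathrm{JH}(\bar\Theta(x'))$. Lemma 4.1 gives a lattice $L\subset\Theta(x')$ with $H^j(K,V_\lambda\otimes L)\ne0$.

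We apply Theorem 3.6 with $k=0$. Put
$$y=t_{b\mathbf 1-pv}\,x'\,t_v,\qquad y_0=t_{(b+1)\mathbf 1-pv}\,x_0\,t_v.$$
Then $\tau(y)=\tau(x')\tilde\omega^b$ and $\bar\tau(y_0)=(\bar\rho^{ss}\otimes\omega^{b+1})|_{I_p}$. Since $\mu_0$ is decreasing, $t_{-pv}x't_v$ is $(\delta-O(1))$-generic. By Lemma 2.7 we can choose $b$ so that $y^\sharp$ is $\delta'$-generic. Proposition 2.6(2) then gives $z^\sharp\in\mathrm{Conv}(a^\sharp)$, where
$$z=y_0(0)-y(0)=\mathbf 1+(x_0(v)-x(v))-\nu+w\lambda.$$
We have $\Sigma(z)=\Sigma(a)$, and (4.1) gives $\xi(z)>a_1+\dots+a_f$. This contradicts the choice of $a$. $\square$

## 5 Patching and the existence of weights

In Theorem 5.2 we show that one weight with cohomology in the cuspidal range produces all the others.

Recall from [ACC+, §6.2] that an absolutely irreducible $\Gamma\subset\mathrm{GL}_n(\mathbb F)$ is *enormous* if:

- it has no nontrivial $p$-group quotient;
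- $H^0(\Gamma,\mathrm{ad}^0)=H^1(\Gamma,\mathrm{ad}^0)=0$;
- every simple submodule of $\mathrm{ad}^0$ has a nonzero vector fixed by a regular semisimple element of $\Gamma$.

We assume that $\bar r(G_{\mathbb Q(\zeta_p)})$ is enormous and that $\mathfrak m$ occurs in cohomology. We fix an auxiliary character $\psi$ and add its ramified primes to $S$.

The argument of [ACC+, §6.2] gives Taylor–Wiles sets $Q_N$, $N\ge1$, of a common size $|Q|$. Their primes are $1$ modulo $p^N$, and $\bar r(\mathrm{Frob}_q)$ has distinct eigenvalues for $q\in Q_N$. The ring of deformations of $\bar r$ unramified outside $S\cup Q_N$ and framed at $S$ is a quotient of
$$R_\infty=R_{\bar\rho}\widehat\otimes R^p,\qquad R^p=\Big(\widehat{\bigotimes}_{\ell\in S\setminus\{p\}}R_{\bar r|G_{\mathbb Q_\ell}}\Big)[[Y_1,\dots,Y_g]].$$
Here $g=n|Q|-h^0(\mathbb R,\mathrm{ad}\,\bar r)$, which equals $n|Q|-\lceil n^2/2\rceil$ by Theorem 3.1(3).

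Let $S_\infty$ be obtained from $\mathcal O[[\mathbb Z_p^{n|Q|}]]$ by adjoining $n^2|S|-1$ framing variables. The lifting rings at $\ell\ne p$ are $\mathcal O$-flat of pure relative dimension $n^2$ [Sho, Theorem 2.5]. So every nonzero $R^{a,\tau}_{\bar\rho}\widehat\otimes R^p$ with $a$ regular has dimension
$$D=1+n^2|S|+n|Q|-\lceil n/2\rceil=\dim S_\infty-l_0.$$

Choose a power series ring $\mathcal R$ over $\mathcal O$ surjecting onto $R_\infty$. For irreducible $\Theta$, let $R'_{j,\Theta}$ be the ring of Proposition 2.9 for $\lambda_*$, $k_j$, $\tau(\Theta)$ and $\psi$.

**Proposition 5.1.** *There are $\mathcal R\widehat\otimes S_\infty$-modules $H^i_\infty(V)$, defined for finite $\mathbb F[\mathrm{GL}_n(\mathbb F_p)]$-modules $V$ and for the lattices $V=V_{\lambda_*}\otimes L$ with $L\subset\Theta$. They are finitely generated over both $\mathcal R$ and $S_\infty$, and have these properties.*

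1. *Short exact sequences of $\mathbb F[\mathrm{GL}_n(\mathbb F_p)]$-modules give long exact sequences. So does multiplication by $\varpi$ on a lattice.*
2. *$H^*_\infty(\sigma)$ is the cohomology of a minimal complex of free $S_\infty/\varpi$-modules of ranks $\dim H^i(K,\sigma)$.*
3. *The support of $H^*_\infty(V_{\lambda_*}\otimes L)$ over $\mathcal R$ lies in $\bigcup_j\operatorname{Spec}(R'_{j,\Theta}\widehat\otimes R^p)$.*
4. *For every Serre weight $\sigma$, the module $H^*_\infty(\sigma)$ is supported on $\operatorname{Spec}R_\infty/\varpi$ and has dimension at most $D-1$.*

*Proof.* The construction is that of [CG], in the form of [ACC+, §6.4]. Let $K_0(Q_N)$ have Iwahori level at $Q_N$. Let $K_m(Q_N)$ be its subgroup with diamond group $(\mathbb Z/p^m)^{n|Q|}$, for $m\le N$. Order the Frobenius eigenvalues at $Q_N$, and localize at the corresponding maximal ideal $\mathfrak n$ of the algebra of $U_q$-operators. Then
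$$H^*(K_0(Q_N),V)_{\mathfrak n}\cong H^*(K,V).$$
This is a calculation in the Iwahori–Hecke algebra which does not depend on the base field ([KT, §6], [ACC+, §6.5]).

Theorem 3.1(1) gives a map from $R_\infty$ to $\mathbb T(K_0(Q_N))/I$ with the framing variables adjoined. We lift it to a map from $\mathcal R$ to the same ring without the quotient by $I$.

Let $S_m$ be the quotient of $S_\infty$ by $\varpi^m$, the $m$th powers of the framing variables, and the $\gamma^{p^m}-1$ for $\gamma\in\mathbb Z_p^{n|Q|}$. Then $\mathcal R\widehat\otimes S_\infty$ acts on
$$H^i(K_0(Q_N),V\otimes S_m)_{\mathfrak n}.\tag{5.1}$$
These groups are computed by minimal complexes over $S_m$ or $S_m/\varpi$, of ranks $\dim H^i(K,V/\varpi)$. Take the ultraproduct over $N$ and then the inverse limit over $m$. This gives $H^i_\infty(V)$, its finiteness over $S_\infty$, and properties 1 and 2.

Let $V=V_{\lambda_*}\otimes L$. Apply Theorem 3.6 to $H^j(K_m(Q_N),V)_{\mathfrak n}$, with $k=k_j$ and every even $b$. For $B$ we take its algebra of Hecke and diamond operators modulo $I$, with the framing variables adjoined. We find that a bounded power of $\ker(\mathcal R\to R'_{j,\Theta}\widehat\otimes R^p)$ acts as zero. By Shapiro's lemma and the universal coefficient sequence, a bounded power of the product of these kernels kills (5.1). This proves 3.

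Let $X$ be one of the standard variables of $S_\infty$. In each ring $B$ above, a bounded power of $X$ lies in the image of $\mathfrak m_{\mathcal R}[X]$. This is clear for framing variables, and it is Proposition 3.5(3) for the others. As before, (5.1) is killed by an element congruent to a bounded power of $X$ modulo $\mathfrak m_{\mathcal R}$. By compactness the same holds in the limit. So $H^*_\infty(V)$ is finite over $\mathcal R$.

Finally, localize at a prime of $\mathcal R\widehat\otimes S_\infty$ outside the supports of all $H^*_\infty(\bar V_{\lambda_*}\otimes\bar L)$. By Lemma 4.1, all $H_\infty^*(\bar V_{\lambda_*}\otimes\sigma')$ vanish there. So does $H^*_\infty(\sigma)$, since $\sigma$ is a direct summand of $\bar V_{\lambda_*}\otimes\bar V_{\lambda_*}^\vee\otimes\sigma$. There are finitely many $L$ up to isomorphism. Thus $H^*_\infty(\sigma)$ is finite over $\mathcal R$, and 4 follows from 3 and Proposition 2.9(1). $\square$

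**Theorem 5.2.** *Assume that $\bar\rho$ is tame and $\mathsf P$-generic, and that $\bar r(G_{\mathbb Q(\zeta_p)})$ is enormous. Suppose that $H^*(K,\sigma_0)$ is nonzero and concentrated in $[q_0,q_0+l_0]$ for some Serre weight $\sigma_0$. Then $H^*(K,\sigma)\ne0$ for all $\sigma\in W^?$.*

*Proof.* Define a cycle of dimension $D-1$ on $\operatorname{Spec}R_\infty/\varpi$ by
$$Z_\infty(\sigma)=\sum_i(-1)^i[H^i_\infty(\sigma)].$$
By Proposition 5.1(1), $Z_\infty$ extends additively to all $\mathbb F[\mathrm{GL}_n(\mathbb F_p)]$-modules. It vanishes on weights outside $W^?$, by Theorem 4.3 and Proposition 5.1(2).

The minimal complex for $\sigma_0$ has length at most $l_0$. Its cohomology is nonzero, of codimension at least $l_0$ over $S_\infty/\varpi$. By [CG, Lemma 6.2], the cohomology lies in a single degree and has codimension exactly $l_0$. Hence $Z_\infty(\sigma_0)\ne0$.

We take $E$ large enough that all components of the rings $R(x)$ and $R^p$, and of their special fibres, are geometrically irreducible. Components of completed tensor products are then products of components [BLGHT, Lemma 3.3].

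Let $u'(x)\ne0$, and put $V=V_{\lambda_*}\otimes L$ with $L\subset\Theta(x)$. Since $\Sigma(\mu_0-x(0))=\Sigma(\lambda_*+\eta)$, both parts of Proposition 2.9 apply. They show that the support of $H^*_\infty(V)$ has special fibre of dimension at most $D-1$, and generic fibre contained in $\operatorname{Spec}(R(x)\widehat\otimes R^p)$. So the $D$-dimensional cycle $\sum(-1)^i[H^i_\infty(V)]$ is a combination of components of that scheme.

Its specialization is $Z_\infty(u'(x))$, by the sequences
$$0\to H^i_\infty(V)/\varpi\to H^i_\infty(\bar V)\to H^{i+1}_\infty(V)[\varpi]\to0.$$
Proposition 2.8(2) now gives
$$Z_\infty(u'(x))=Z(u'(x))\times y(x),\tag{5.2}$$
where $y(x)$ is a rational combination of components of $\operatorname{Spec}R^p/\varpi$.

The $u'(x)$ span $\mathbb Q[W^?]$ and $Z_\infty(\sigma_0)\neq0$. So some component $\mathcal Y$ occurs in some $y(x)$. Let $m(x)$ be its coefficient in $y(x)$. Let $Z_{\mathcal Y}(\sigma)$ be the cycle on $\operatorname{Spec}R_{\bar\rho}/\varpi$ which is the coefficient of $\mathcal Y$ in $Z_\infty(\sigma)$. Then (5.2) gives
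$$Z_{\mathcal Y}(u'(x))=m(x)Z(u'(x)).$$
Since $Z$ is injective, $Z^{-1}\circ Z_{\mathcal Y}$ is an endomorphism of $\mathbb Q[W^?]$ having every nonzero $u'(x)$ as an eigenvector. By Proposition 2.5 it is a scalar, and this scalar is nonzero by the choice of $\mathcal Y$. Thus $Z_\infty(\sigma)\ne0$ for every $\sigma\in W^?$. Proposition 5.1(2) finishes the proof. $\square$

## 6 The cohomological degrees of obvious weights

Throughout this section, $K$ is small and the image of $\bar r$ contains $\mathrm{SL}_n(\mathbb F_p)$. The goal is Theorem 6.2.

### 6.1 Some results on Selmer groups

Choose distinct primes $\ell_0,\ell_1\notin S$ with $\ell_0\nmid2(p-1)|\bar r(G_{\mathbb Q})|$ and $\ell_1\equiv1\pmod{2(p-1)}$. Put $S_1=S\cup\{\ell_0,\ell_1\}$. Let $\psi$ be the product of:

- a character of conductor $\ell_1$, sign $\varsigma$ and order prime to $p$, whose image contains $\mu_{p-1}$;
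- a character of the cyclotomic $\mathbb Z_{\ell_0}$-extension, of large order.

This is an auxiliary character. Let $\bar r_1$ be $\bar r\otimes\bar\psi\omega^{b+1}$ or its dual, and put
$$M_1=\wedge^2\bar r_1,\qquad M_2=\bar r_1,\qquad M_3=\mathrm{Sym}^2\bar r_1.$$
These modules are absolutely irreducible.

If the second character has large enough order, then $H^0(G_{\mathbb Q_\ell},M_i^\vee(1))=0$ for all $\ell\in S_1\setminus\{p\}$ and all $b$. For $\ell\in S$ this holds because $\psi(\mathrm{Frob}_\ell)$ has large order. At $\ell_0$ and $\ell_1$, inertia acts by nontrivial scalars.

The next lemma uses the method of [MR].

**Lemma 6.1.** *Let $\mathcal L_i\subset H^1(G_{\mathbb Q_p},M_i)$ be subspaces with*
$$\dim\mathcal L_i-h^0(G_{\mathbb Q_p},M_i)\le\dim M_i^{c=1}.\tag{6.1}$$
*For $N\geq1$ put $B=\mathbb F[z]/(z^{p^N})$. There is a set $Q$ of primes, of size bounded independently of $N$, and a character $\chi:G_{\mathbb Q}\to1+zB$, unramified outside $Q$ and trivial on $G_{\mathbb Q_p}$, such that $z$ kills*
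$$\{y\in H^1(G_{\mathbb Q,S_1\cup Q},M_i\otimes\chi^e)\mid y_p\in\mathcal L_i\otimes B\}\tag{6.2}$$
*for all $i$ and $e=\pm1,\pm2$.*

*Proof.* We construct $Q$ and a homomorphism $\phi:G_{\mathbb Q}\to\mathbb Z/p^N$ one prime at a time, starting from $Q=\emptyset$ and $\phi=0$. Each $q\in Q$ will be $1$ modulo $p^N$, with $\bar r_1(\mathrm{Frob}_q)$ semisimple and $\bar\phi=\phi\bmod p$ ramified at $q$.

Define a Selmer group $\mathrm{Sel}(M_i)\subset H^1(G_{\mathbb Q,S_1\cup Q},M_i)$ as follows. At $p$ the local condition is $\mathcal L_i$. At the other primes of $S_1$ there is no condition. At $q\in Q$ the condition is $\bar\phi\otimes M_i^{\mathrm{Frob}_q}$. By (6.1) and the Greenberg–Wiles formula, the dual Selmer group is at least as large as $\mathrm{Sel}(M_i)$.

Let $F$ be generated by $\zeta_{p^N}$, $p^{1/p^N}$ and the $q^{1/p}$ for $q\in Q$. The group $\bar r_1(G_F)$ contains $\mathbb F_p^\times\mathrm{SL}_n(\mathbb F_p)$, because $F/\mathbb Q$ is solvable and unramified at $\ell_1$.

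Since $p$ is large, this group contains diagonal elements $\gamma_i$ with $\dim M_i^{\gamma_i}=1$ and $M_{i'}^{\gamma_i}=0$ for $i'<i$. Indeed, impose on the diagonal entries the relation $\alpha_1\alpha_2=1$, $\alpha_1=1$ or $\alpha_1=-1$ respectively, and choose them otherwise generically.

Suppose that $0\neq y\in\mathrm{Sel}(M_i)$, and take a nonzero dual Selmer class $y'$. Let $F'$ be the extension of $F$ cut out by $\bar r$ and $\psi$. Inertia at $\ell_0$ is central in $\mathrm{Gal}(F'/\mathbb Q)$ and acts on $M_i$ and $M_i^\vee(1)$ by nontrivial scalars. So $y$ and $y'$ restrict to nonzero homomorphisms on $G_{F'}$. By irreducibility they remain nonzero in the $\gamma_i$-coinvariants.

A group is not the union of two cosets of index at least $3$. So Chebotarev's theorem gives a new prime $q$ such that:

- $q$ splits completely in $F$;
- $\bar r_1(\mathrm{Frob}_q)=\gamma_i$;
- both $y$ and $y'$ are nonzero at $q$.

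Add $q$ to $Q$, and add to $\phi$ a surjection onto $\mathbb Z/p^N$ of conductor $q$. Since $q$ splits in $F$, this changes neither $\phi$ on $G_{\mathbb Q_p}$ nor $\bar\phi$ at the earlier primes.

By reciprocity with $y'$, every class in the new $\mathrm{Sel}(M_i)$ is unramified at $q$, and hence zero at $q$. So the new group is strictly smaller than the old one. The groups $\mathrm{Sel}(M_{i'})$ with $i'<i$ do not change, and the others grow by at most $\dim M_{i'}$. Treating $i=1,2,3$ in turn, we make all three vanish, in a number of steps bounded independently of $N$.

Put $\chi=(1+z)^\phi$. If $z$ does not kill (6.2), that group has an element $y$ with $z^2y=0\neq zy$. Since $H^0(G_{\mathbb Q},M_i)=0$, the class $y$ comes from the $z^2$-torsion of $M_i\otimes\chi^e$. This module is an extension of $M_i$ by itself with class $e\bar\phi$.

The image $\bar y\in H^1(M_i)$ of $y$ is nonzero, lies in $\mathcal L_i$ at $p$, and satisfies $\bar y\cup\bar\phi=0$. At $q\in Q$, the kernel of cup product with $\bar\phi$ is $\bar\phi\otimes M_i^{\mathrm{Frob}_q}$. So $\bar y\in\mathrm{Sel}(M_i)=0$, a contradiction. $\square$

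### 6.2 Vanishing outside the cuspidal range

**Theorem 6.2.** *Assume that $\bar\rho$ is tame and $\delta$-generic. If $\sigma$ is an obvious weight, then $H^i(K,\sigma)=0$ for $i\notin[q_0,q_0+l_0]$.*

*Proof.* **The choice of coefficients.** Let $\sigma$ correspond to $w\in\mathfrak S_n$. For $a\in\mathcal E$, put
$$\lambda=a-\eta-\mathbf 1,\qquad x=t_{-w(\lambda+\eta)}x_0,\qquad V=V_\lambda\otimes L,$$
where $L$ is a lattice in $\Theta(x)$.

By (2.1), the only weight $\nu$ of $V_\lambda$ for which $t_\nu x$ is admissible is $w\lambda$. So Proposition 2.4 and Theorem 4.3 give $H^*(K,\bar V)\cong H^*(K,\sigma)$. Also $H^*(K,V)$ is torsion, by Theorem 3.1(2) and Clozel's purity lemma.

Suppose that the theorem fails. If the top degree of $H^*(K,\sigma)$ exceeds $q_0+l_0$, let $j$ be that degree and put $l=d-j$. Otherwise let $j$ be one more than the bottom degree and put $l=j$. In both cases $l\le q_0$, and $H^j(K,V)\ne0$ for every $a\in\mathcal E$.

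Put $n'=\lfloor n/2\rfloor$. There is a set $J\subset\{1,\dots,n\}$ with
$$\sum_{t\in J}t=l,\qquad|J|\le n',\qquad l-|J|\le q_0-n'.\tag{6.3}$$
For $l=q_0$, take $J=\{n-1,n-3,\dots\}$. To lower $l$ by one, lower the least element of $J$, deleting it when it reaches zero.

Let $a'\in\mathcal E$ have positive coordinates $3^t$ for $t\in J$, and negative coordinates otherwise. In the first case let $a$ be the decreasing rearrangement of $-a'$, and put $r_1=r'^\vee$. In the second case let $a=a'$ and $r_1=r'$. Then $e(a)=d-j$, so §3.2 applies with $k=0$ and the character $\psi$ of §6.1. By Lemma 2.7, we choose $b$ so that $(t_{b\mathbf 1}x)^\sharp$ is $\delta'$-generic.

**The local conditions.** On $I_p$, the representation $\bar r'$ is $\bar\tau(t_{wa}t_{b\mathbf 1}x)$. We apply Proposition 2.6(3) in dimensions $n$ and $2n+1$. It shows that $\bar r_1|_{G_{\mathbb Q_p}}$ has a lift $\rho_1$ over $\mathcal O$ with Hodge–Tate weights $a'$, such that $\rho_1^\sharp$ has type $(a^\sharp,\tau'^\sharp)$. It also shows that the lifting ring $\tilde R$ of this type is formally smooth.

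Let $\mathcal L_1,\mathcal L_2,\mathcal L_3$ be the images of the integral Bloch–Kato groups $H^1_f$ of $\wedge^2\rho_1$, $\rho_1$ and $\mathrm{Sym}^2\rho_1$. Every tangent vector of $\tilde R/\varpi$ lifts to an $\mathcal O[X]/(X^2)$-point of $\tilde R$ through $\rho_1^\sharp$. So its $(1,2)$ block lies in $\mathcal L_2$, and its $(1,3)$ block lies in $\mathcal L_1\oplus\mathcal L_3$.

The left side of (6.1) is the number of positive Hodge–Tate weights. The right side is computed from Theorem 3.1(3):

| Module | Positive weights | $\dim M_i^{c=1}$ |
|---|---|---|
| $M_1$ | $l-\#J$ | $q_0-n'$ |
| $M_2$ | $\#J$ | at least $n'$ |
| $M_3$ | $l$ | $q_0-n'+n$ |

Hence (6.3) gives (6.1).

**The contradiction.** Take $B$, $Q$ and $\chi$ from Lemma 6.1. Apply Proposition 3.5 and Theorem 3.6 with $r=\bar r$. The ring $B$ is self-injective, and $\chi$ is trivial on $G_{\mathbb Q_p}$. So Theorem 3.6(2) and Lemma 6.1 show that $z$ kills
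$$(A_{12}/A_{13}A_{32})\otimes_AB\quad\text{and}\quad(A_{13}/A_{12}A_{23})\otimes_AB.$$
Put $\mathcal N=A_{12}\oplus A_{13}$. As $A_{23}A_{32}$ maps to zero in $B$, it follows that $z^2$ kills $\mathcal N\otimes_AB$.

Let $C$ bound the dimensions of the groups $H^1(G_{\mathbb Q,S_1\cup Q},\operatorname{Hom}(\bar r_\beta,\bar r_\alpha))$. It can be chosen independently of $N$. Theorem 3.6(2) for the map $A\to\mathbb F$ shows that each $A_{\alpha\beta}/A_{\alpha\gamma}A_{\gamma\beta}$ has at most $C$ generators. By Nakayama's lemma, each $A_{\alpha\beta}$ has at most $C+C^2$ generators. Therefore
$$z^{4(C+C^2)}\in\mathrm{Fitt}_B(\mathcal N\otimes_AB).\tag{6.4}$$

We claim that $\mathcal N$ is a faithful $A$-module. Otherwise one of the representations of Proposition 3.5(2) has a direct summand $r''$ lifting $\bar r_1$. By self-duality, $r''^\vee$ is a different summand. So the Hodge–Tate weights of $r''$ are $\pm a_1,\dots,\pm a_n$ for some choice of signs. Their sum is zero, since $\det r''$ is a de Rham character of $G_{\mathbb Q}$ which is pure of weight $0$. This is impossible for separated $a$.

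Thus $\mathrm{Fitt}_A(\mathcal N)=0$, and the ideal in (6.4) is zero. This is a contradiction once $p^N>4(C+C^2)$. $\square$

## 7 Applications to Herzig's conjecture

We take $\mathsf P$ as in Proposition 2.8, multiplied by the linear factors which ensure $\delta$-genericity. The next lemma is well known.

**Lemma 7.1.** *If $n=3$, then $H^i(K,\sigma)=0$ for $i\notin\{2,3\}$ and every Serre weight $\sigma$.*

*Proof.* First let $i\le1$. By the Hochschild–Serre spectral sequence, it suffices to treat constant coefficients at a principal level $K(N)$ with $p\mid N$.

By the congruence subgroup property [BMS], $H^1(Y_{K(N)},\mathbb F)$ dies at a deeper level $K(N')$. So the cohomology in degrees $0$ and $1$ is
$$H^i\big(K(N)/K(N'),H^0(Y_{K(N')},\mathbb F)\big).$$
Its eigensystems are attached to twists of $1\oplus\omega\oplus\omega^2$, whereas $\bar r$ is irreducible. Degrees $4$ and $5$ follow from Theorem 3.1(2) and Poincaré duality. $\square$

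**Theorem 7.2.** *Let $n=3$. Assume that $\bar\rho$ is tame and $\mathsf P$-generic, and that $\bar r(G_{\mathbb Q(\zeta_p)})$ is enormous. Then $W(\bar r,K)$ is either empty or equal to $W^?(\bar\rho)$.*

*Proof.* Here $[q_0,q_0+l_0]=[2,3]$. Combine Theorem 4.3, Lemma 7.1 and Theorem 5.2. $\square$

**Theorem 7.3.** *Assume that $\bar\rho$ is tame and $\mathsf P$-generic, and that the image of $\bar r$ contains $\mathrm{SL}_n(\mathbb F_p)$. Then the four statements of Theorem 1.3 are equivalent.*

*Proof.* The group $\bar r(G_{\mathbb Q(\zeta_p)})$ contains the perfect group $\mathrm{SL}_n(\mathbb F_p)$, and it is enormous. The first two conditions hold by [GHTT], since $p\geq2n+2$. The third holds because $\mathrm{ad}^0$ is irreducible.

The implications $1\Rightarrow2\Rightarrow3$ follow from Proposition 2.4(4) and Theorem 4.3. Theorem 6.2, applied at a small level for both signs, gives $3\Rightarrow4$. Theorems 4.3 and 5.2 give $4\Rightarrow1$. $\square$

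## References

[ACC+] P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, *Potential automorphy over CM fields*, Ann. of Math. 197 (2023).

[ADP] A. Ash, D. Doud, D. Pollack, *Galois representations with conjectural connections to arithmetic cohomology*, Duke Math. J. 112 (2002).

[AGI+] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-packets of classical groups*, arXiv:2410.13504.

[Art] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61 (2013).

[AS] A. Ash, W. Sinnott, *An analogue of Serre's conjecture for Galois representations and Hecke eigenclasses in the mod p cohomology of GL(n,Z)*, Duke Math. J. 105 (2000).

[BC] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).

[BGK] B. Bhatt, T. Gee, M. Kisin, *Reduction modulo p of crystalline Galois representations via $\mu_p$-equivariance*, arXiv:2607.08660.

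[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).

[BLGHT] T. Barnet-Lamb, D. Geraghty, M. Harris, R. Taylor, *A family of Calabi–Yau varieties and potential automorphy II*, Publ. RIMS 47 (2011).

[BMS] H. Bass, J. Milnor, J.-P. Serre, *Solution of the congruence subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$*, Publ. Math. IHÉS 33 (1967).

[Car] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. 161 (2012); *Monodromy and local-global compatibility for $l=p$*, Algebra Number Theory 8 (2014).

[CG] F. Calegari, D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018).

[CLH] A. Caraiani, B. Le Hung, *On the image of complex conjugation in certain Galois representations*, Compos. Math. 152 (2016).

[Clo] L. Clozel, *Motifs et formes automorphes*, in Automorphic forms, Shimura varieties, and L-functions I (1990).

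[CN] A. Caraiani, J. Newton, *On the modularity of elliptic curves over imaginary quadratic fields*, arXiv:2301.10509.

[EG] M. Emerton, T. Gee, *Moduli stacks of étale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts*, Ann. of Math. Studies 215.

[EGH] M. Emerton, T. Gee, F. Herzig, *Weight cycling and Serre-type conjectures for unitary groups*, Duke Math. J. 162 (2013).

[En] J. Enns, *On weight elimination for $\mathrm{GL}_n(\mathbb Q_{p^f})$*, Math. Res. Lett. 26 (2019).

[FS] J. Franke, J. Schwermer, *A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups*, Math. Ann. 311 (1998).

[GHTT] R. Guralnick, F. Herzig, R. Taylor, J. Thorne, *Adequate subgroups*, appendix to J. Thorne, *On the automorphy of l-adic Galois representations with small residual image*, J. Inst. Math. Jussieu 11 (2012).

[GK] T. Gee, M. Kisin, *The Breuil–Mézard conjecture for potentially Barsotti–Tate representations*, Forum Math. Pi 2 (2014).

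[Har] G. Harder, *A congruence between a Siegel and an elliptic modular form*, in The 1-2-3 of modular forms (2008).

[HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.

[Her] F. Herzig, *The weight in a Serre-type conjecture for tame n-dimensional Galois representations*, Duke Math. J. 149 (2009).

[Hev] B. Hevesi, *Ordinary parts and local-global compatibility at $\ell=p$*, arXiv:2311.13514.

[HN] T. Haines, B. C. Ngô, *Alcoves associated to special fibers of local models*, Amer. J. Math. 124 (2002).

[Kis] M. Kisin, *Potentially semi-stable deformation rings*, J. Amer. Math. Soc. 21 (2008).

[KT] C. Khare, J. Thorne, *Potential automorphy and the Leopoldt conjecture*, Amer. J. Math. 139 (2017).

[LL] D. Le, B. Le Hung, *The weight part of Serre's conjecture over CM fields*, arXiv:2501.02382.

[LLL] D. Le, B. Le Hung, B. Levin, *Weight elimination in Serre-type conjectures*, Duke Math. J. 168 (2019).

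[LLLM] D. Le, B. Le Hung, B. Levin, S. Morra, *Local models for Galois deformation rings and applications*, Invent. Math. 231 (2023).

[Mou] A. Moussaoui, *Centre de Bernstein dual pour les groupes classiques*, Represent. Theory 21 (2017).

[MP] A. Moy, G. Prasad, *Jacquet functors and unrefined minimal K-types*, Comment. Math. Helv. 71 (1996).

[MR] B. Mazur, K. Rubin, *Diophantine stability*, Amer. J. Math. 140 (2018).

[NT] J. Newton, J. Thorne, *Torsion Galois representations over CM fields and Hecke algebras in the derived category*, Forum Math. Sigma 4 (2016).

[Rib] K. Ribet, *A modular construction of unramified p-extensions of $\mathbb Q(\mu_p)$*, Invent. Math. 34 (1976).

[Sch] P. Scholze, *On torsion in the cohomology of locally symmetric varieties*, Ann. of Math. 182 (2015).

[Sho] J. Shotton, *The Breuil–Mézard conjecture when $l\ne p$*, Duke Math. J. 167 (2018).

[YZ] X. Yang, X. Zhu, *On the generic part of the cohomology of Shimura varieties of abelian type*, arXiv:2505.04329.
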